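\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}

\begin{document}

\title{Gap lengths of Denjoy sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_1>\lambda_2>\cdots$ be the lengths of the gaps of the minimal Cantor set of a $C^1$ circle diffeomorphism. McDuff asked in 1981 whether $\lambda_i/\lambda_{i+1}$ must tend to $1$. We show that the answer is no. For every irrational rotation number there is an example in which $\lambda_i/\lambda_{i+1}=3$, as for the middle-third Cantor set, for all $i$ outside a set of density zero. There are also counterexamples of class $C^{1+\tau}$ for every $\tau<1$. On the other hand, the numbers $\log\lambda_i$ are always dense modulo any positive number.
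\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Let $\T=\R/\Z$. Our aim is to settle a question of McDuff \cite{McD81} on the Cantor sets that occur as minimal sets of $C^1$ diffeomorphisms of $\T$.

By a \emph{Denjoy diffeomorphism} we mean an orientation-preserving $C^1$ diffeomorphism $f$ of $\T$ that has an irrational rotation number and is not minimal. Such an $f$ has a unique minimal set $K$, which is a Cantor set and is called its \emph{Denjoy set}. The components of $\T\setminus K$ are the \emph{gaps} of $K$. We list their distinct lengths as
\[
\lambda_1>\lambda_2>\lambda_3>\cdots .
\]
Denjoy \cite{Den32} showed that these maps exist, and that $f'$ cannot have bounded variation. Examples of class $C^{1+\tau}$ exist for every $\tau<1$, see \cite{Her79}.

McDuff \cite{McD81} proved that the sequence $\lambda_i/\lambda_{i+1}$ is bounded and has $1$ as a limit point. In particular the middle-third Cantor set, for which $\lambda_i=3^{-i}$, is not a Denjoy set. She asked whether one always has
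\begin{equation}\label{e-conj}
\lim_{i\to\infty}\lambda_i/\lambda_{i+1}=1.
\end{equation}
This assertion has become known as McDuff's conjecture. It holds whenever $f'=1$ on $K$, as in the classical examples. Further families of Cantor sets were shown not to be Denjoy sets in \cite{Ker02,Por07,BIP14}. The survey \cite{Ath15} is devoted to the conjecture and to the partial results of McDuff and of Iglesias and Portela. To our knowledge the conjecture has remained open.

Our approach has a loose parallel in the work of Feng, Rao and Wang \cite{FRW15} on self-similar subsets of the middle-third Cantor set, which proceeds in two steps. First, a dense set of logarithmic scales would put some point into a gap, so the scales must be commensurable with $3$. Second, once the scales are discrete, the problem becomes one of adding signed digits, and the answer depends on whether a carry occurs. We study the logarithms of the gap lengths along an orbit of $f$. We begin with the following restriction.

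\begin{thm}\label{thm1}
Let $f$ be a Denjoy diffeomorphism, let $I$ be a gap of its Denjoy set, and let $\rho>1$. Then every point of $\T$ is a limit point of the sequence $\log_\rho|f^n(I)|\pmod 1$, $n\geq0$.
\end{thm}

Thus the gap lengths of a Denjoy set cannot stay away from any geometric progression of intervals. This may look like evidence for \eqref{e-conj}. However, the proof of Theorem \ref{thm1} singles out one delicate case, in which $f'$ is essentially a power of a fixed number on $K$. In that case we can use an addition with carries. In \cite{FRW15} a carry is an obstruction, whereas we shall produce carries on purpose. This leads to our main result.

\begin{thm}\label{thm2}
For every irrational $\alpha$ there are a Denjoy diffeomorphism $f$ with rotation number $\alpha$, and a set $E\subset\N\cup\{0\}$ of density zero, such that the Denjoy set $K$ of $f$ has the following properties:
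\begin{itemize}
\item[(i)] $f'(x)\in\{3,1/3\}$ for all $x\in K$;
\item[(ii)] for each $j\geq0$, the interval $(3^{-j-1},3^{-j})$ contains at most one of the $\lambda_i$, and it contains none if $j\notin E$;
\item[(iii)] for each $j\geq 0$ with $j\notin E$, the number $3^{-j}$ is one of the $\lambda_i$.
\end{itemize}
Consequently $\lambda_i/\lambda_{i+1}=3$ for all $i$ outside a set of density zero. In particular, McDuff's conjecture is false.
\end{thm}

So the set of gap lengths of the middle-third Cantor set becomes that of a Denjoy set after a change on a set of scales of density zero. By McDuff's theorem, or by Theorem \ref{thm1}, the set $E$ cannot be finite.

One might hope to rescue the conjecture by assuming more smoothness. Our last theorem shows that no H\"older condition on $f'$ with exponent less than $1$ is enough. For exponent $1$ there are no Denjoy diffeomorphisms at all.

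\begin{thm}\label{thm3}
For every $\tau\in(0,1)$ there is a Denjoy diffeomorphism of class $C^{1+\tau}$ for which $\limsup_{i\to\infty}\lambda_i/\lambda_{i+1}>1$.
\end{thm}

Here is the plan of the paper. Theorem \ref{thm1} is proved in Section \ref{S2}. In Section \ref{S3} we introduce an addition with carries, and show that the carries can keep a walk from falling below a given level. Section \ref{S4} gives a criterion for a family of numbers to be the gap lengths of a Denjoy set. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{S5}, and Section \ref{S6} contains some further remarks. The facts about irrational rotations that we use are collected in Appendix \ref{SA}.

\section{The proof of Theorem \ref{thm1}}\label{S2}

We first recall some standard facts, see \cite{Her79}. Let $f$ be a Denjoy diffeomorphism with rotation number $\alpha$ and Denjoy set $K$. Every forward orbit in $K$ is dense in $K$. There is a continuous monotone map $\pi:\T\to\T$ of degree one with $\pi\circ f=\pi+\alpha$, which is constant on each gap. The images $f^n(I)$, $n\in\Z$, of a gap $I$ are pairwise disjoint gaps.

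The description of minimal sets in the next proof is the classical one for circle extensions (cf. \cite{Fur61}).

\begin{proof}[Proof of Theorem \ref{thm1}]
For $n\in\Z$ let $x_n$ be the left endpoint of $f^n(I)$, and put
\[
V(n)=-\log_\rho|f^n(I)|,\qquad \varphi=-\log_\rho f'.
\]
Then $V\geq0$, and $V(n)\to\infty$ as $|n|\to\infty$. By the mean value theorem and the uniform continuity of $\varphi$,
\begin{equation}\label{e-2.1}
V(n+1)-V(n)-\varphi(x_n)\to0\qquad(|n|\to\infty).
\end{equation}
Define $F:K\times\T\to K\times\T$ by $F(x,\theta)=(f(x),\theta+\varphi(x))$. Let $Z$ be the set of limit points of $(x_n,V(n)\bmod1)$ as $n\to+\infty$. It is compact and non-empty, and $F(Z)\subset Z$ by \eqref{e-2.1}. It suffices to prove that $Z=K\times\T$.

Let $M\subset Z$ be a minimal set for $F$. It projects onto $K$. The rotations of the second coordinate commute with $F$, so each translate $M+\theta$ is minimal, and hence is equal to $M$ or disjoint from it. Therefore each fibre of $M$ over $K$ is a coset of the closed subgroup
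\[
G=\{\theta\in\T:\ M+\theta=M\}.
\]
If $G=\T$, then $M=K\times\T$ and we are done.

Suppose then that $G$ is finite, of order $k$. In this case
\[
M=\{(x,\theta):\ k\theta=\psi(x)\bmod 1\}
\]
for a function $\psi:K\to\T$. Its graph is a continuous image of $M$, so $\psi$ is continuous. Since $K$ is totally disconnected, we may lift $\psi$ to a continuous real function, again denoted by $\psi$. The invariance of $M$ shows that the continuous function
\[
m=k\varphi-\psi\circ f+\psi
\]
takes integer values on $K$. Hence finitely many gaps cut $K$ into pieces on which $m$ is constant. So there is a step function $\widetilde m$ on $\T$ such that $m=\widetilde m\circ\pi$ on $K$, apart from finitely many points. In particular
\begin{equation}\label{e-2.2}
m(x_n)=\widetilde m(\pi(x_0)+n\alpha)\quad\text{for all but finitely many }n\in\Z.
\end{equation}

Define $\sigma:\Z\to\Z$ by $\sigma(0)=0$ and $\sigma(n+1)-\sigma(n)=m(x_n)$, and set
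\[
W(n)=kV(n)-\psi(x_n)-\sigma(n).
\]
By \eqref{e-2.1}, $W(n+1)-W(n)\to0$ as $|n|\to\infty$. Together with \eqref{e-2.2} and equidistribution, this gives $kV(n)/n\to\int\widetilde m$ both as $n\to+\infty$ and as $n\to-\infty$. Since $V\geq0$, we conclude that $\int\widetilde m=0$. By \eqref{e-2.2} and Lemma \ref{lem-DK}, $\sigma$ is bounded along the denominators $q_j$ of the convergents of $\alpha$. Hence $W(q_j)\to\infty$.

Thus $W$ is unbounded on $\N$ while its increments tend to $0$. It follows that every $\theta_0\in\T$ is a limit point of
\[
W(n)\equiv kV(n)-\psi(x_n)\pmod 1,\qquad n\to+\infty.
\]
Hence $Z$ meets the set $M_{\theta_0}=\{(x,\theta):k\theta-\psi(x)=\theta_0\bmod1\}$. This set is a translate of $M$, so it is minimal and is therefore contained in $Z$. The sets $M_{\theta_0}$ cover $K\times\T$, which finishes the proof.
\end{proof}

\section{A carry principle}\label{S3}

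In the last proof, the integer part $\sigma$ returned to a bounded range infinitely often, and all the growth of $V$ came from the slowly varying term $W$. To disprove \eqref{e-conj} we must let $W$ grow while $V$ takes very few values. We do this by attaching to an integer counter a small fractional part which sometimes overflows.

Fix an irrational $\alpha$. Let $\chi:\T\to\{1,-1\}$ equal $1$ on $[0,1/2)$ and $-1$ on $[1/2,1)$, and write
\[
S_n(x)=\sum_{i=0}^{n-1}\chi(x+i\alpha).
\]

\begin{de}\label{de-sign}
The four \emph{sign sequences} of $\alpha$ are the sequences $(\xi_n)_{n\geq0}$ given, for $y_0\in\{0,1/2\}$, by
\[
\xi_n=\chi(y_0+n\alpha)\ \ \text{(forward)},\qquad
\xi_n=-\chi(y_0-(n+1)\alpha)\ \ \text{(backward)}.
\]
For a sign sequence we write $s_n=\xi_0+\cdots+\xi_{n-1}$.
\end{de}

Any $r$ consecutive terms of a sign sequence form a word $\chi(x),\ldots,\chi(x+(r-1)\alpha)$, or such a word reversed and negated. So Lemma \ref{lem-osc} gives two properties of every sign sequence:
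\begin{itemize}
\item[(P1)] $\sup_n|s_{n+N}-s_n|\leq\sup_x|S_N(x)|=o(N)$ as $N\to\infty$.
\item[(P2)] For each $R\in\N$ there is $T(R)\in\N$, depending only on $\alpha$ and $R$, such that every interval $[n_0,n_0+T(R)]$ with $n_0\geq 0$ contains times $n<n'$ with $s_{n'}-s_n\geq R$.
\end{itemize}
We take $T(R)$ increasing in $R$. Clearly $T(R)\geq R$.

\begin{de}\label{de-ladder}
Let $a\in\Z$ and let $h\geq2$ be an integer. The \emph{ladder} of order $h$ with \emph{foot} $a$ is the set
\[
\{a+i(1+1/h):\ i=0,1,\ldots,h\}.
\]
Its \emph{top} is the integer $a+h+1$. The points with $0<i<h$ are its \emph{inner rungs}. If $b\in\Z$ and $H$ is a positive multiple of $h+1$, the \emph{block} of order $h$ on $[b,b+H]$ is the family of ladders of order $h$ with feet $b,\ b+(h+1),\ \ldots,\ b+H-(h+1)$.
\end{de}

Suppose that we are given blocks on pairwise disjoint intervals. Let $\Sigma$ be the union of $\Z$ and all their ladders. For $v\in\Sigma$ and $\xi=\pm1$ we define $v\oplus\xi\in\Sigma$ as follows. If $v$ is an inner rung of a ladder of order $h$, or if $v$ is the foot of such a ladder and $\xi=1$, then
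\[
v\oplus\xi=v+\xi(1+1/h).
\]
In all other cases $v\oplus\xi=v+\xi$. A step from the highest inner rung of a ladder to its top is called a \emph{carry}. The $i$-th inner rung has integer part $a+i$, and so
\begin{equation}\label{e-floor}
\lfloor v\oplus\xi\rfloor=
\begin{cases}
\lfloor v\rfloor+\xi+1&\text{if the step is a carry},\\
\lfloor v\rfloor+\xi&\text{otherwise}.
\end{cases}
\end{equation}

\begin{ex}
Take one ladder of order $3$ with foot $0$. Starting from $0$, three steps up and three steps down give
\[
0\to\tfrac43\to\tfrac83\to4\to3\to2\to1.
\]
The signs add up to zero, but one unit has been gained.
\end{ex}

In the next two lemmas, $(\xi_n)$ is a sign sequence and $(V(n))$ is a sequence in $\Sigma$ with $V(n+1)=V(n)\oplus\xi_n$. We assume that one of the given blocks has order $h$ and lies on $[b,b+H]$.

\begin{lem}\label{lem-carry}
Suppose that $n<n'$, that $V(n),V(n')\in[b,b+H]$, and that $s_{n'}-s_n\geq2h$. Then a carry occurs between the times $n$ and $n'$.
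\end{lem}

\begin{proof}
Suppose not. By \eqref{e-floor}, $\lfloor V\rfloor$ moves by unit steps on $[n,n']$, and $\lfloor V(n')\rfloor\geq\lfloor V(n)\rfloor+2h$. Let $a$ be the least element of $b+(h+1)\Z$ with $a\geq\lfloor V(n)\rfloor$. Then
\[
b\leq a\quad\text{and}\quad a+h\leq\lfloor V(n')\rfloor\leq b+H,
\]
so $a$ is the foot of a ladder of the block.

Consider the last time in $[n,n']$ at which $\lfloor V\rfloor=a$. No inner rung has integer part $a$, so $V=a$ at that time. The next step goes up, onto the first inner rung of this ladder. From then until time $n'$, the sequence neither returns to the foot nor makes a carry, so it stays on the inner rungs. Hence $\lfloor V(n')\rfloor\leq a+h-1$, a contradiction.
\end{proof}

By (P1), for each $h\geq2$ we can fix a multiple $N(h)$ of $T(2h)$ such that
\begin{equation}\label{e-N}
\sup_x|S_{N(h)}(x)|<N(h)/T(2h).
\end{equation}
We take $N(h)$ increasing in $h$. The next lemma says that a long enough block acts as a barrier.

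\begin{lem}\label{lem-barrier}
Suppose that $H\geq4N(h)$. If $V(n_0)\geq b+N(h)$, then $V(n)\geq b$ for all $n\geq n_0$.
\end{lem}

\begin{proof}
Write $N=N(h)$ and $T=T(2h)$. By induction it suffices to show that if $V(n)\geq b+N$, then $V\geq b$ on $[n,n+N]$ and $V(n+N)\geq b+N$.

In one step $\lfloor V\rfloor$ falls by at most $1$ and rises by at most $2$. This gives the first assertion, and it gives the second one when $V(n)\geq b+2N$. Assume now that $V(n)<b+2N$. Then $V$ stays in $[b,b+4N]\subset[b,b+H]$ during $[n,n+N]$. Split this time interval into $N/T$ intervals of length $T$. By (P2) and Lemma \ref{lem-carry}, each of them contains a carry. By \eqref{e-floor} and \eqref{e-N},
\[
\lfloor V(n+N)\rfloor-\lfloor V(n)\rfloor\geq s_{n+N}-s_n+N/T>0.
\]
Hence $V(n+N)\geq b+N$.
\end{proof}

\section{A criterion for gap lengths}\label{S4}

We now turn sequences such as those of Section \ref{S3} into diffeomorphisms. This is Denjoy's construction, applied to the orbits of the two discontinuities of $\chi$.

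\begin{pro}\label{pro-real}
Let $\alpha$ be irrational and let $c>0$. Suppose that to each of the four sign sequences $(\xi_n)$ we attach a real sequence $(V(n))_{n\geq1}$ such that
\begin{equation}\label{e-err}
\varepsilon_n:=V(n+1)-V(n)-c\,\xi_n\to0.
\end{equation}
Suppose also that the sum $\Lambda$ of the numbers $e^{-V(n)}$, over all $n\geq1$ and all four sequences, is less than $1$. Then there is a Denjoy diffeomorphism $f$ with rotation number $\alpha$ such that:
\begin{itemize}
\item[(i)] $f'\in\{e^c,e^{-c}\}$ on its Denjoy set $K$;
\item[(ii)] the gap lengths of $K$ are the numbers $e^{-V(n)}$ and $(1-\Lambda)/2$;
\item[(iii)] if $0<\tau<1$ and $\varepsilon_n=O(e^{-\tau V(n)})$ for all four sequences, then $f$ is of class $C^{1+\tau}$.
\end{itemize}
\end{pro}

\begin{proof}
Let $\mathcal O\subset\T$ be the union of the two disjoint orbits $\Z\alpha$ and $1/2+\Z\alpha$. For $y_0\in\{0,1/2\}$ put $\ell_{y_0}=(1-\Lambda)/2$. For $n\geq1$ put $\ell_{y_0\pm n\alpha}=e^{-V(n)}$, where $V$ is attached to the forward sequence of $y_0$ for the sign $+$, and to the backward sequence for the sign $-$. Then $\sum_{y\in\mathcal O}\ell_y=1$. Define $\gamma_y$ by
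\[
\ell_{y+\alpha}=e^{-c\chi(y)}(1+\gamma_y)\,\ell_y .
\]
By Definition \ref{de-sign} and \eqref{e-err}, $\gamma_y\to0$ as $y$ leaves the finite subsets of $\mathcal O$. Under the hypothesis of (iii), $\gamma_y=O(\ell_y^\tau)$.

Regard $\mathcal O$ as a subset of $[0,1)$, and set
\[
L_y=\sum_{z\in\mathcal O,\ z<y}\ell_z,\qquad I_y=(L_y,L_y+\ell_y).
\]
Since $\mathcal O$ is dense, the arcs $I_y$ have disjoint closures in $\T$. So $K=\T\setminus\bigcup_yI_y$ is a Cantor set, and it has measure zero. There is a continuous monotone map $\pi:\T\to\T$ of degree one with $\pi(I_y)=\{y\}$. Its only non-trivial fibres are the closures of the $I_y$.

The complement of $I_0\cup I_{1/2}$ consists of two disjoint closed arcs $A_+$ and $A_-$. We label them so that $I_y\subset A_\pm$ when $\chi(y)=\pm1$ and $y\neq0,1/2$. Define $g=e^{\mp c}$ on $K\cap A_\pm$. If $y\neq0,1/2$ and $|\gamma_y|<1/2$, define $g$ on $I_y$ by
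\[
g(L_y+t\ell_y)=e^{-c\chi(y)}\bigl(1+6\gamma_y\,t(1-t)\bigr),\qquad 0<t<1.
\]
On the closure of each of the finitely many remaining gaps $I_y$, let $g$ be any positive smooth function that has the prescribed values at the endpoints and has integral $\ell_{y+\alpha}$. Then $g$ is positive, and it is continuous on $\T$ because $\gamma_y\to0$. Moreover $\int_{I_y}g=\ell_{y+\alpha}$ for every $y$. Hence $\int_\T g=1$, and
\[
f(x)=L_\alpha+\int_0^xg\pmod1
\]
is a $C^1$ diffeomorphism of $\T$ with $f'=g$.

We have $\int_0^{L_y}g=\sum_{z<y}\ell_{z+\alpha}$. Since a rotation preserves the cyclic order, this is the length of the positively oriented arc from $L_\alpha$ to $L_{y+\alpha}$. Thus $f(I_y)=I_{y+\alpha}$, and by continuity $\pi\circ f=\pi+\alpha$. So $f$ has rotation number $\alpha$, and the arcs $I_y$ are wandering. The minimal set of $f$ is therefore contained in $K$. It is mapped onto $\T$ by $\pi$, so it contains every point of $K$ that is not an endpoint of a gap. Hence it equals $K$. This proves (i) and (ii).

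Finally assume that $\gamma_y=O(\ell_y^\tau)$. Then $g$ is $\tau$-H\"older on the closure of each gap, with a constant independent of the gap. Since $g$ is constant on $K\cap A_+$ and on $K\cap A_-$, it is $\tau$-H\"older on $A_+$ and on $A_-$, and hence on $\T$.
\end{proof}

\section{The proofs of Theorems \ref{thm2} and \ref{thm3}}\label{S5}

\begin{proof}[Proof of Theorem \ref{thm2}]
We place blocks far apart, with slowly increasing orders. The blocks will stop $V$ from falling back, and the oscillations in (P2) will take it from one block to the next.

Put $H(h)=4(h+1)N(h)$. Choose integers $2\leq h_1\leq h_2\leq\cdots$ that tend to infinity so slowly that
\begin{equation}\label{e-slow}
T\bigl(2h_{k+1}H(h_{k+1})\bigr)\leq\sqrt k\quad\text{for all large }k.
\end{equation}
Let $b_1$ be a large positive integer, to be fixed below, and set $b_{k+1}=b_k+h_kH(h_k)$. For each $k$ we place a block of order $h_k$ on $[b_k,b_k+H(h_k)]$. These intervals are disjoint. For each of the four sign sequences define
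\[
V(1)=b_1+N(h_1),\qquad V(n+1)=V(n)\oplus\xi_n.
\]

Let $n_k$ be the first time at which $V\geq b_k+N(h_k)$, so that $n_1=1$. Suppose that $n_k$ is finite. By Lemma \ref{lem-barrier},
\begin{equation}\label{e-above}
V(n)\geq b_k\quad\text{for all }n\geq n_k.
\end{equation}
Put $R_k=b_{k+1}+N(h_{k+1})-b_k$. This number does not depend on $b_1$, and it is at most $2h_{k+1}H(h_{k+1})$. By (P2) there are times $n<n'$ in $[n_k,n_k+T(R_k)]$ with $s_{n'}-s_n\geq R_k$. By \eqref{e-floor} and \eqref{e-above}, $V(n')\geq b_k+R_k$. Hence all the $n_k$ are finite, and $n_{k+1}\leq n_k+T(R_k)$. It follows that
\[
\sum_{n\geq1}3^{-V(n)}\leq\sum_{k\geq1}T(R_k)\,3^{-b_k}\leq3^{1-b_1}\sum_{k\geq1}T(R_k)\,3^{-k}.
\]
The last series converges by \eqref{e-slow}. We fix $b_1$ so large that the right-hand side is less than $1/12$.

By \eqref{e-above}, only ladders of order at least $h_k$ are used after time $n_k$. Therefore
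\[
|V(n+1)-V(n)-\xi_n|\leq1/h_k\quad\text{for }n\geq n_k.
\]
So Proposition \ref{pro-real} applies to the four sequences $V(n)\log3$, with $c=\log3$ and $\Lambda<1/3$. We obtain a Denjoy diffeomorphism with rotation number $\alpha$ that satisfies (i). Its gap lengths are the numbers $3^{-V(n)}$ and the single further number $(1-\Lambda)/2\in(1/3,1)$.

Let $E$ consist of the integers in $[0,V(1)]$ and those in the intervals $[b_k,b_k+H(h_k))$, $k\geq1$. An interval $(j,j+1)$ contains at most one point of $\Sigma$, and it contains none unless $j$ lies in one of the latter intervals. This gives (ii). The sequence $\lfloor V(n)\rfloor$ tends to infinity, and it skips an integer only during a carry, in which case the skipped integer lies in $E$. So it takes every non-negative value $j\notin E$, and at that time $V(n)=j$. This gives (iii).

Next we check that $E$ has density zero. If $b_k\leq J<b_{k+1}$, then
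\[
\#(E\cap[0,J])\leq V(1)+1+\sum_{i<k}H(h_i)+H(h_k).
\]
The sum over $i<k$ is $o(b_k)$, because $b_k>\sum_{i<k}h_iH(h_i)$ and $h_i\to\infty$. Also $H(h_k)\leq\sqrt k=o(b_k)$ for large $k$, by \eqref{e-slow}. Hence $\#(E\cap[0,J])=o(J)$.

Finally, by (ii) and (iii) the number of $i$ with $\lambda_i\geq3^{-J}$ is $J+o(J)$. Whenever neither $j$ nor $j+1$ lies in $E$, the numbers $3^{-j}$ and $3^{-j-1}$ are consecutive terms of $(\lambda_i)$. So $\lambda_i/\lambda_{i+1}=3$ for all but $o(J)$ of these indices $i$.
\end{proof}

For Theorem \ref{thm3} the errors $\varepsilon_n$ have to be much smaller, so each unit gained must be spread over a very long time. We therefore choose $\alpha$ so that the sums $s_n$ stay low for a long time, and soon afterwards stay high for a long time.

\begin{proof}[Proof of Theorem \ref{thm3}]
\emph{Step 1: the rotation number.} We define the partial quotients $a_1,a_2,\ldots$ of $\alpha$ inductively, together with an infinite set $\mathcal K\subset\N$. Let $q_k$ be the denominators of the convergents. We take partial quotients equal to $1$ until we reach an index $k$ such that
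\begin{itemize}
\item $q_k$ is odd and $a_1+\cdots+a_k\leq2k$;
\item $q_k>q_{k'}^3$ for all $k'$ already placed in $\mathcal K$.
\end{itemize}
Such an index is reached, since consecutive denominators are coprime. We put $k$ into $\mathcal K$, set $a_{k+1}=40k$, and repeat.

Then $a_1+\cdots+a_k\leq42k$ for every $k$. Since $q_k$ grows at least exponentially, \eqref{e-ost} gives $\sup_x|S_n(x)|=O(\log n)$. Fix $\eta\in(0,1/10)$ with $\tau(1+9\eta)<1$, and then fix $c>0$ so small that
\begin{equation}\label{e-small}
c\,|s_n|\leq\eta\log n\qquad(n\geq2)
\end{equation}
for all four sign sequences.

\emph{Step 2: a low and a high time interval.} Fix a sign sequence. Let $k\in\mathcal K$, and write $q=q_k$, $a=40k$ and $Q=(3a+2)q$. Note that $Q=q^{1+o(1)}$ as $k\to\infty$. By Lemma \ref{lem-ramp} there are times $q\leq u<u'\leq(3a+1)q$ with
\[
s_{u'}-s_u\geq a/2-3>16k.
\]
By \eqref{e-ost}, $s$ changes by at most $8k$ in any $q$ or fewer steps. Hence the intervals $P=[u,u+q]$ and $P'=[u',u'+q]$ satisfy
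\begin{equation}\label{e-sep}
\max_{P}s+1\leq\min_{P'}s.
\end{equation}
In particular they are disjoint. Both lie in $[q,Q]$.

\emph{Step 3: the sequences $V$.} For $k\in\mathcal K$ choose $t_k\in c\Z$ with
\[
|t_k-(1+5\eta)\log q_k|\leq c.
\]
We use the same $t_k$ for all four sign sequences. Put $W_0(n)=(1+2\eta)\log n$. In the notation of Step 2, let
\[
W_1=t_k-c\max_Ps\in c\Z,\qquad W_2=(1+8\eta)\log q.
\]
By \eqref{e-small}, $W_0(Q)<W_1<W_2<W_0(q^2)$ when $k$ is large. We discard finitely many elements of $\mathcal K$, so that this and the other inequalities for large $k$ below hold for all $k\in\mathcal K$.

For each $k\in\mathcal K$ define $W$ on $[u,q^2]$ as follows:
\begin{itemize}
\item on $P$, it increases linearly from $W_0(u)$ to $W_1$;
\item on $[u+q,u']$, it equals $W_1$;
\item on $P'$, it increases linearly from $W_1$ to $W_2$;
\item on $[u'+q,q^2]$, it equals $\max(W_2,W_0)$.
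\end{itemize}
The intervals $[u,q^2]$ for different $k$ are disjoint. Outside them put $W=W_0$. Finally set
\[
V(n)=W(n)+c\,s_n.
\]

We have $W_0(n)-2\leq W(n)\leq(1+8\eta)\log n$. So by \eqref{e-small},
\begin{equation}\label{e-V}
(1+\eta)\log n-2\leq V(n)\leq(1+9\eta)\log n\qquad(n\geq2).
\end{equation}
In particular $\sum_ne^{-V(n)}<\infty$. The error $\varepsilon_n=W(n+1)-W(n)$ is $O(q^{-1}\log q)$ on the intervals $P$ and $P'$, and $O(1/n)$ elsewhere. Thus $|\varepsilon_n|\leq n^{-1+o(1)}$. By \eqref{e-V} and the choice of $\eta$, we get $\varepsilon_n=O(e^{-\tau V(n)})$.

\emph{Step 4: $V$ avoids the open interval $(t_k,t_k+c)$ when $k$ is large.} We go through the ranges of $n\geq 2$ in order.
\begin{itemize}
\item Let $n<u$. If $W(n)=W_0(n)$, then $V(n)\leq(1+3\eta)\log Q<t_k$. Otherwise $n\leq q_{k'}^2<q^{2/3}$ for an earlier $k'\in\mathcal K$, and \eqref{e-V} gives $V(n)\leq\frac23(1+9\eta)\log q<t_k$.
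\item For $n\in P$ we have $V(n)\leq W_1+c\max_Ps=t_k$.
\item For $u+q\leq n\leq u'$ we have $V(n)\in c\Z$, and $(t_k,t_k+c)$ contains no point of $c\Z$.
\item For $n\in P'$ we have $V(n)\geq W_1+c\min_{P'}s\geq t_k+c$, by \eqref{e-sep}.
\item For $u'+q\leq n\leq q^2$ we have $V(n)\geq W_2-2\eta\log q>t_k+c$.
\item For $n\geq q^2$, \eqref{e-V} gives $V(n)\geq2\log q-2>t_k+c$.
\end{itemize}

Now change finitely many terms of the four sequences so that $\Lambda<1$. Proposition \ref{pro-real} gives a Denjoy diffeomorphism of class $C^{1+\tau}$. For all large $k\in\mathcal K$, none of its gap lengths lies in $(e^{-t_k-c},e^{-t_k})$. Since $t_k\to\infty$, we conclude that $\limsup\lambda_i/\lambda_{i+1}\geq e^c>1$.
\end{proof}

\section{Generalizations and remarks}\label{S6}

\begin{rem}
The number $3$ in Theorem \ref{thm2} may be replaced by any $\rho>1$. One takes $c=\log\rho$ and $b_1$ large. The only change is that the length $(1-\Lambda)/2$ is now compared with the powers of $\rho$, which affects one value of $j$. In these examples $\limsup\lambda_i/\lambda_{i+1}=\rho$. So this upper limit takes every value in $[1,\infty)$, and the two restrictions found by McDuff are sharp.
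\end{rem}

The diffeomorphisms of Theorem \ref{thm2} are not of class $C^{1+\tau}$ for any $\tau>0$. This is forced by properties (i) and (ii), which make $\lambda_i$ decay exponentially, as the next proposition shows.

\begin{pro}
Let $f$ be a Denjoy diffeomorphism of class $C^{1+\tau}$, where $0<\tau<1$. Suppose that for some $\rho>1$, all values of $f'$ on the Denjoy set are integer powers of $\rho$. Then $\sum_i\lambda_i^\tau=\infty$.
\end{pro}

\begin{proof}
Fix a gap $I$ and let $V(n)=-\log_\rho|f^n(I)|$. There is a constant $C$ such that $V(n+1)-V(n)$ lies within $C|f^n(I)|^\tau$ of an integer, for every $n$. Let $B_i\subset\T$ be the closed arc of radius $C\lambda_i^\tau$ centred at $-\log_\rho\lambda_i$. If $|f^n(I)|=\lambda_i$, then $B_i$ contains both $V(n)$ and $V(n+1)$ modulo $1$.

Suppose that $\sum_i\lambda_i^\tau<\infty$. For large $n_0$, the arcs that occur in this way for $n\geq n_0$ form a connected set of measure less than $1/2$. This set contains $V(n)\bmod1$ for all $n\geq n_0$, which contradicts Theorem \ref{thm1}.
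\end{proof}

\begin{rem}
The proof of Theorem \ref{thm3} uses a special rotation number. We do not know whether \eqref{e-conj} can fail for a diffeomorphism of class $C^{1+\tau}$, with $\tau$ close to $1$, whose rotation number has bounded partial quotients.
\end{rem}

\appendix
\section{}\label{SA}

We collect here the facts about rotations that were used above. Let $\alpha$ be irrational, with partial quotients $a_k$ and convergents $p_k/q_k$. The first fact is the Denjoy--Koksma inequality.

\begin{lem}[{\cite[Chapter VI]{Her79}}]\label{lem-DK}
If $g:\T\to\R$ has bounded variation, then for all $k$ and all $x\in\T$,
\[
\Bigl|\sum_{i=0}^{q_k-1}g(x+i\alpha)-q_k\int_\T g\Bigr|\leq\operatorname{Var}(g).
\]
\end{lem}

Every $n<q_k$ can be written as $\sum_{i<k}d_iq_i$ with integers $0\leq d_i\leq a_{i+1}$. Since $\int\chi=0$ and $\operatorname{Var}(\chi)=4$, it follows that
\begin{equation}\label{e-ost}
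|S_n(x)|\leq4(a_1+\cdots+a_k)\qquad(k\geq 1,\ n\leq q_k,\ x\in\T).
\end{equation}

The next lemma is classical. The unboundedness of $S_n$ is a special case of a theorem of Kesten \cite{Kes66}, and we recall the usual eigenfunction proof.

\begin{lem}\label{lem-osc}
We have $\sup_x|S_n(x)|=o(n)$. Moreover, for each $R\in\N$ there is $T$ such that, for every $x\in\T$ and either choice of sign, there are $0\leq n<n'\leq T$ with $\pm(S_{n'}(x)-S_n(x))\geq R$.
\end{lem}

\begin{proof}
The first assertion is Weyl's equidistribution theorem, which holds uniformly in $x$ for step functions.

Suppose that the $S_n$ were uniformly bounded. Then $v=\limsup_nS_n$ would be a measurable integer-valued function with $v(x)=\chi(x)+v(x+\alpha)$. The function $(-1)^v$ would change sign under the rotation by $\alpha$ and be invariant under the rotation by $2\alpha$. This is impossible, since the latter rotation is ergodic.

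Hence $|S_r(x_0)|\geq R$ for some $r$ and $x_0$. The step function $S_r$ is right continuous and satisfies $S_r(x+1/2)=-S_r(x)$. So $S_r\geq R$ on some arc, and $S_r\leq-R$ on another. Every orbit enters each of these arcs within a bounded time, and the second assertion follows.
\end{proof}

\begin{lem}\label{lem-ramp}
Suppose that $q=q_k$ is odd and that $a=a_{k+1}\geq40$. Then for every $x\in\T$ and either choice of sign, there are $0\leq n<n'\leq3aq$ with $\pm(S_{n'}(x)-S_n(x))\geq a/2-3$.
\end{lem}

\begin{proof}
Replacing $x$ by $x+1/2$ changes the sign, so we treat the sign $+$. Let $p=p_k$ and $\delta=|q\alpha-p|$. Then
\[
\frac1{(a+2)q}<\delta<\frac1{aq}.
\]
Put $J=(\delta,\frac1{2q}-\delta)+\frac1q\Z$. Let $z\in J$ and $0\leq i<q$. The point $z+i\alpha$ lies within $\delta$ of $z+ip/q$, and the latter point is at distance more than $\delta$ from $0$ and from $1/2$. Since $p$ and $q$ are coprime and $q$ is odd,
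\[
S_q(z)=\sum_{i=0}^{q-1}\chi(z+i/q)=\frac{q+1}2-\frac{q-1}2=1.
\]

The points $x+rq\alpha$, for $r=0,1,\ldots,2(a+2)$, move around $\T$ in a fixed direction with steps of length $\delta$, and travel a distance greater than $2/q$. So they traverse a whole component of $J$. That component has length greater than $(a/2-2)\delta$, and hence contains at least $a/2-3$ consecutive points of the sequence. Adding up $S_q$ over these points proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ath15} K. Athanassopoulos, Denjoy $C^1$ diffeomorphisms of the circle and McDuff's question, \emph{Expo. Math.} 33 (2015), 48--66.

\bibitem{BIP14} L. Bordignon, J. Iglesias and A. Portela, About $C^1$-minimality of the hyperbolic Cantor sets, \emph{Bull. Braz. Math. Soc.} 45 (2014).

\bibitem{Den32} A. Denjoy, Sur les courbes d\'efinies par les \'equations diff\'erentielles \`a la surface du tore, \emph{J. Math. Pures Appl.} 11 (1932), 333--375.

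\bibitem{FRW15} D.-J. Feng, H. Rao and Y. Wang, Self-similar subsets of the Cantor set, \emph{Adv. Math.} 281 (2015), 857--885.

\bibitem{Fur61} H. Furstenberg, Strict ergodicity and transformation of the torus, \emph{Amer. J. Math.} 83 (1961), 573--601.

\bibitem{Her79} M. R. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 49 (1979), 5--233.

\bibitem{Ker02} A. N. Kercheval, Denjoy minimal sets are far from affine, \emph{Ergodic Theory Dynam. Systems} 22 (2002), 1803--1812.

\bibitem{Kes66} H. Kesten, On a conjecture of Erd\H{o}s and Sz\"usz related to uniform distribution mod 1, \emph{Acta Arith.} 12 (1966), 193--212.

\bibitem{McD81} D. McDuff, $C^1$-minimal subsets of the circle, \emph{Ann. Inst. Fourier (Grenoble)} 31 (1981), 177--193.

\bibitem{Por07} A. Portela, New examples of Cantor sets in $S^1$ that are not $C^1$-minimal, \emph{Bull. Braz. Math. Soc.} 38 (2007), 623--633.

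\end{thebibliography}

\end{document}
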